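\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\spc}{\mathfrak{s}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[Topologically Knotted Lagrangian Surfaces of Every Genus]
{Topologically Knotted Lagrangian\\ Surfaces of Every Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53D12, 57K43; Secondary 57M05, 57K33, 57K45}

\begin{abstract}
For every closed surface, orientable or not, we construct infinitely many homotopic Lagrangian embeddings in a closed, simply connected, symplectic four-manifold whose complements have pairwise non-isomorphic fundamental groups. Such families were previously known for tori. The proof rests on a characterization of the fundamental groups of symplectic caps, which also determines all Lagrangian knot groups.
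\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

The Lagrangian knot problem of Eliashberg and Polterovich \cite{EP2} asks to what extent a Lagrangian surface in a symplectic $4$-manifold is determined by its homotopy class. There are unknottedness theorems in cotangent bundles (see \cite{EP1} and \cite{HI}) and for spheres in rational surfaces (see \cite{LW}). In the opposite direction, Seidel \cite{Se1} found Lagrangian spheres that are smoothly isotopic but not Lagrangian isotopic. Vidussi \cite{V}, followed by Fintushel and Stern \cite{FS1}, found infinitely many homologous, smoothly non-isotopic Lagrangian tori in closed, simply connected $4$-manifolds, and Auckly \cite{Au} showed that such tori can be knotted even topologically, with different fundamental groups of the complements. The question of other genera is raised in \cite{FS2}. To our knowledge, the published families of topologically knotted Lagrangian surfaces in closed, simply connected $4$-manifolds all consist of tori; see \cite{PS} for a recent survey.

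The torus is special because it has the form $S^1\times\gamma$, so that it can inherit the knotting of a curve $\gamma$ in a $3$-manifold. When the normal bundle is non-trivial, it is hard to find even one surface with an interesting complement. A Lagrangian sphere, for instance, has self-intersection $-2$. Kronheimer asked whether a surface of non-zero, square-free self-intersection in a simply connected $4$-manifold must have simply connected complement, and this was disproved only recently, by Hughes and Ruberman \cite{HR}. Their examples come from smooth bordism theory, which provides no symplectic form, while the symplectic surfaces with prescribed groups of Kim and Ruberman \cite{KR} have self-intersection $0$. In both constructions the ambient manifold depends on the group.

We distinguish surfaces by the groups of their complements, following the work of Park, Poddar and Vidussi \cite{PPV} on symplectic surfaces of self-intersection $0$. They start with surfaces that differ by winding $p$ times around a region where a surgery has been performed. Homology does not see $p$, but the group of the complement acquires a Dehn surgery relation with exponent $p$. They then double along a surface that carries this entire group, so that the gluing neither adds generators nor imposes relations. Both steps have analogues here. The first involves a Lefschetz thimble, which can be made part of any surface. The second involves the fiber of a Lefschetz fibration, and will let us close up a $4$-manifold with complete control of $\pi_1$. The outcome is the following.

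\begin{theorem}\label{main}
Let $L$ be any closed connected surface, orientable or not. There exist a closed, simply connected, symplectic $4$-manifold $X$ and pairwise homotopic Lagrangian embeddings of $L$ in $X$, with images $\{L_p\mid p\geq 0\}$, such that
\[
\pi_1(X\setminus L_p)\:\cong\:\SL_{20}(\zz/p\zz).
\]
In particular, the pairs $(X,L_p)$ are pairwise non-homeomorphic.
\end{theorem}

The closing-up procedure holds in general. A {\it cap}\/ of a closed, connected, cooriented contact $3$-manifold $(Y,\xi)$ is a compact connected symplectic $4$-manifold with strongly concave boundary $(Y,\xi)$. We write $\spc_\xi$ for the spin$^c$ structure determined by $\xi$.

\begin{theorem}\label{thm:cap}
Let $G$ be a finitely presented group and $\rho:\pi_1(Y)\to G$ a homomorphism. The following are equivalent.
\begin{enumerate}
\item There are a cap $C$ of\/ $(Y,\xi)$ and an isomorphism $\pi_1(C)\cong G$ under which the inclusion of\/ $Y$ induces $\rho$.
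\item The class $[Y,\spc_\xi,\rho]$ vanishes in the bordism group $\Omega_3^{{\rm spin}^c}(BG)$.
\end{enumerate}
If $G$ is perfect, they are also equivalent to $\rho_*[Y]=0\in H_3(G;\zz)$.
\end{theorem}

For the standard $S^3$ this is Gompf's realization theorem \cite{G}, and for trivial $G$ it contains the existence of caps (see \cite{EH} and \cite{E2}). Since every finitely presented group embeds in a finitely presented acyclic group \cite{BDM}, it shows that every contact $3$-manifold has a cap into which its fundamental group injects. It also classifies Lagrangian knot groups. Denote by $S^*L$ the unit cotangent bundle of $L$, by $\xi_L$ its canonical contact structure, and by $\mu\in\pi_1(S^*L)$ the class of the fiber.

\begin{corollary}\label{cor:groups}
Let $G$ be finitely presented. A homomorphism $\rho:\pi_1(S^*L)\to G$ is isomorphic to the peripheral homomorphism $\pi_1(\partial\nu L)\to\pi_1(X\setminus L)$ of a Lagrangian embedding in some closed, simply connected, symplectic $4$-manifold $X$ if and only if $\rho(\mu)$ normally generates $G$ and $[S^*L,\spc_{\xi_L},\rho]=0$. In particular, the groups of Lagrangian spheres in such manifolds are exactly the groups of smooth spheres of self-intersection $-2$ in closed, simply connected $4$-manifolds.
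\end{corollary}

The proof of Theorem~\ref{main} runs as follows. In Section~\ref{sec:construction} we remove a neighborhood of a regular fiber from a Lefschetz fibration over the disk, and drag the resulting hole $p$ times around a critical value. This carries a thimble to a sequence of Lagrangian disks with a common boundary, which we complete to closed surfaces $L_p$ in a Liouville domain $U$. In Section~\ref{sec:pi_1} we glue to $U$ a cap provided by Theorem~\ref{thm:cap}, and show that the complement of $L_p$ has the group of the cap modulo the $p$-th power of one commutator. Theorem~\ref{thm:cap} and Corollary~\ref{cor:groups} are proved in Section~\ref{sec:caps}, which is independent of the two sections before it.

\section{Construction}\label{sec:construction}

Fix a closed connected surface $L$. The goal of this section is a Liouville domain $U$ containing the surfaces $L_p$, together with a diffeomorphism of $U$ that takes each of them to the next. We write $t_\gamma$ for the right-handed Dehn twist along a curve $\gamma$.

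Let $P$ be the oriented surface obtained by plumbing three copies of the disk cotangent bundle of $S^1$, with zero sections $a$, $b$ and $c$, in the following pattern. The curves $a$ and $c$ meet at two points $x_1,x_2$ of opposite signs, $a$ and $b$ meet at one point, and $b$ is disjoint from $c$. Thus $P$ is a Liouville surface that retracts onto the graph $a\cup b\cup c$, and the three curves are exact.

Let $\pi:E\to\Delta$ be an exact Lefschetz fibration over the disk, with fiber $P$ over an interior point $o$, and with vanishing cycles $a$, $b$, $c$ along three disjoint paths from $o$ to the critical values $y_a$, $y_b$, $y_c$ (see \cite[Section~1]{Se2}). It carries a $1$-form $\Theta$ such that $d\Theta$ is positive on the fibers and K\"ahler near the critical points. Near the horizontal boundary $\partial P\times\Delta$ the fibration is a product and $\Theta$ is pulled back from $P$. We can assume that the connection defined by $d\Theta$ is flat outside three small disks around the critical values. To achieve this, pull back by a map $\Delta\to\Delta$ that is the identity near the critical values and collapses the complement of the three disks onto a graph.

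Let $O$ be a small open disk centered at $o$, over whose closure we trivialize $E$ by parallel transport. We set
\[
B=\Delta\setminus O,\qquad M=\pi^{-1}(B).
\]
The boundary of $M$ is the union of $\pi^{-1}(\partial\Delta)$, $\partial P\times B$ and $P\times\partial O$.

Choose an arc $\delta\subset B$ from $y_c$ to $\partial\Delta$ that meets the three vanishing paths only at $y_c$. Let $D_0\subset M$ be the thimble over $\delta$, and let $\Lambda=\partial D_0$. The restriction of $\Theta$ to $D_0$ is closed, hence exact. After subtracting the differential of a function supported near $D_0$, we may suppose that it vanishes. Choose a Liouville form $\lambda$ on the annulus $B$ whose restriction to $\delta$ vanishes near $\partial\Delta$. For large $R$, the form
\[
\theta=\Theta+R\,\pi^*\lambda
\]
makes $M$, with its corners rounded, a Liouville domain. Every thimble over an arc in $B$ is Lagrangian for $d\theta$. As $\theta|_{D_0}$ vanishes near $\Lambda$, the knot $\Lambda$ is Legendrian and the Liouville field is tangent to $D_0$ near it.

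Let $L^\circ$ be $L$ with an open disk removed. Build $L^\circ$ from a collar of its boundary by means of $1$-handles and one $2$-handle, and attach the corresponding Weinstein handles to $M$ along $\Lambda$. This amounts to attaching the disk cotangent bundle of $L^\circ$ along a neighborhood of $\Lambda$ (see \cite{W} and \cite{EGL}). We obtain a Liouville domain and a Lagrangian copy of $L$ in its interior,
\begin{equation}\label{eq:U}
U=M\cup D^*L^\circ,\qquad L_0=D_0\cup_\Lambda L^\circ .
\end{equation}

We now move the hole. Sliding the vanishing path of $y_a$ over $y_c$ by a Hurwitz move gives a new path from $o$ to $y_a$, with vanishing cycle
\[
a'=t_c^{\pm1}(a).
\]
Let $\epsilon(t)$, $t\in[0,1]$, be a loop in the flat region that follows the new path, circles $y_a$ once and returns to $o$. Its holonomy $\tau:P\to P$ is isotopic to $t_{a'}$ relative to $\partial P$. Choose an isotopy $\psi_t$ of $\Delta$, starting at the identity and supported in the interior of the flat region, such that $\psi_t(o)=\epsilon(t)$ and $\psi_1$ is the identity on $O$. Let $\Psi_t$ be its horizontal lift to $E$. Then $\varphi=\Psi_1$ preserves $M$, and
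\begin{equation}\label{eq:phi}
\varphi=
\begin{cases}
{\rm id} & \text{near } \pi^{-1}(\partial\Delta),\\
{\rm id}\times\psi_1 & \text{on } \partial P\times B,\\
\tau\times{\rm id} & \text{on } P\times\partial O.
\end{cases}
\end{equation}
We extend $\varphi$ to $U$ by the identity, and define
\[
D_p=\varphi^p(D_0),\qquad L_p=\varphi^p(L_0)=D_p\cup_\Lambda L^\circ .
\]
The disks $D_p$ are isotopic in $E$, but the isotopy passes through the part of $E$ that we have removed.

\begin{proposition}\label{prop:Lp}
The surfaces $L_p$ are Lagrangian in $U$, and each cycle $D_p-D_0$ is zero in $H_2(M;\zz)$.
\end{proposition}

\begin{proof}
Over the flat region $\Psi_t$ moves points along the leaves of the horizontal foliation, and elsewhere it is the identity. It therefore preserves the connection, and $D_p$ is the thimble over the arc $\psi_1^p(\delta)\subset B$. So $D_p$ is Lagrangian, and by (\ref{eq:phi}) it agrees with $D_0$ near $\Lambda$. This proves the first claim.

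For the second, it suffices to show that $\varphi^{-1}(D_0)-D_0$ is nullhomologous in $M$, and then apply powers of $\varphi$. In $E$ this cycle bounds the $3$-chain swept out by the disks $\Psi_t^{-1}(D_0)$. The class of this chain in
\[
H_3(E,M)\cong H_3(P\times\overline O,P\times\partial O)\cong H_1(P)
\]
is its intersection with the fiber over $o$. Each crossing of $\epsilon$ with $\delta$ contributes a parallel transport of $c$, counted with the sign of the crossing. Since $c\cdot a=c\cdot b=0$, the class $[c]\in H_1(P)$ is fixed by the whole monodromy group, so the total is $\pm(\epsilon\cdot\delta)[c]$. Up to sign, $\epsilon\cdot\delta$ is the winding number of $\epsilon$ about $y_c$, which is $0$.
\end{proof}

\section{Fundamental groups}\label{sec:pi_1}

The pairs $(U,L_p)$ are all diffeomorphic. However, $\varphi$ acts non-trivially on $\partial U$, and a cap with a sufficiently large fundamental group detects this action. We write $\ncl{\,\cdot\,}$ for normal closure and $[x,y]=xyx^{-1}y^{-1}$.

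\begin{theorem}\label{thm:fundamental}
Let $G$ be a finitely presented perfect group, and let $\rho_0:\pi_1(S^*L)\to G$ satisfy $(\rho_0)_*[S^*L]=0\in H_3(G;\zz)$. Put $m=\rho_0(\mu)$, and let $u\in G$ be arbitrary. Then $U$ embeds symplectically in a closed symplectic $4$-manifold $X$ such that, for all $p\geq0$,
\begin{equation}\label{eq:formula}
\pi_1(X\setminus L_p)\:\cong\: G\big/\ncl{[m,u]^p}.
\end{equation}
\end{theorem}

Let us first deduce Theorem~\ref{main}. There is a homomorphism $\pi_1(S^*L)\to\zz/4$ that sends $\mu$ to $2$. Indeed, put $n=\chi(L)$. With a suitable orientation of $\mu$, the group $\pi_1(S^*L)$ is
\[
\Big\langle x_i,y_i,\mu \;\Big|\; \mu \text{ central},\ \prod[x_i,y_i]=\mu^{n}\Big\rangle
\quad\text{or}\quad
\Big\langle x_i,\mu \;\Big|\; x_i\mu x_i^{-1}=\mu^{-1},\ \prod x_i^2=\mu^{n}\Big\rangle,
\]
according to whether $L$ is orientable or not. In the first case $n$ is even and we send $x_i,y_i$ to $0$. In the second there are $2-n$ generators $x_i$, and we send each of them to $1$.

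Next, map the generator of $\zz/4$ to the element of $\SL_5(\zz)$ that permutes $e_1,e_2,e_3,e_4$ cyclically and sends $e_5$ to $-e_5$. Let $\rho_1:\pi_1(S^*L)\to\SL_5(\zz)$ be the composition, and let
\[
\rho_0=\rho_1\oplus\rho_1\oplus\rho_1\oplus\rho_1:\ \pi_1(S^*L)\longrightarrow G=\SL_{20}(\zz).
\]
The group $G$ is finitely presented and perfect. Because $\SL_5(\zz)$ is perfect, the K\"unneth formula gives $H_3(\SL_5(\zz)^4)=H_3(\SL_5(\zz))^4$. The four block inclusions of $\SL_5(\zz)$ are conjugate in $G$, so $(\rho_0)_*[S^*L]$ is four times the image of $(\rho_1)_*[S^*L]$. The latter class comes from $H_3(\zz/4)=\zz/4$, and hence $(\rho_0)_*[S^*L]=0$.

The element $m$ is a permutation matrix that exchanges $e_1$ with $e_3$ and fixes $e_5$. Let $u$ send $e_5$ to $e_5+e_1$ and fix the other basis vectors. Then $[m,u]$ sends $e_5$ to $e_5+e_3-e_1$ and fixes the other basis vectors, so it is conjugate in $G$ to an elementary matrix $I+E_{ij}$. By the theorem of Mennicke \cite{Me} and Bass, Lazard and Serre \cite{BLS}, for $N\geq3$ the normal closure of $I+pE_{ij}$ in $\SL_N(\zz)$ is the kernel of the surjection onto $\SL_N(\zz/p\zz)$. Thus (\ref{eq:formula}) reads $\pi_1(X\setminus L_p)\cong\SL_{20}(\zz/p\zz)$.

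For $p=1$ this group is trivial, and so is its quotient $\pi_1(X)$. Proposition~\ref{prop:Lp} and the Hurewicz theorem now show that the disks $D_p$ are homotopic in $X$ relative to $\Lambda$, so the embeddings $\varphi^p|_{L_0}$ are homotopic. Finally, $\SL_{20}(\zz/p\zz)$ determines $p$. It is infinite only for $p=0$; otherwise its non-abelian composition factors determine the primes dividing $p$, and its order then determines $p$. This proves Theorem~\ref{main}.

We turn to Theorem~\ref{thm:fundamental}, beginning with the complement of $L_0$ in $U$.

\begin{lemma}\label{lemma:U}
The inclusion of $P\times\partial O$ induces an isomorphism
\[
\big(\pi_1(P)/\ncl{a,b}\big)\times\zz\:\cong\:\pi_1(M\setminus D_0),
\]
under which $c$ is a meridian of $D_0$. The group $\pi_1(U\setminus L_0)$ is the quotient of $\pi_1(M\setminus D_0)\ast\pi_1(S^*L)$ by the relation $c=\mu^{\pm1}$. Moreover, $\partial U$ is connected and $\pi_1(\partial U)\to\pi_1(U\setminus L_0)$ is onto.
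\end{lemma}

\begin{proof}
Let $\Delta_c\subset B$ be a disk neighborhood of the union of $\delta$ and the vanishing path of $y_c$. The preimage $\pi^{-1}(\Delta_c)$ contains a $4$-ball $N$, fibered over $\Delta_c$ by annular neighborhoods of $c$, and outside $N$ it is a product. The pair $(N,D_0)$ is modeled on $(\cc^2,\rr^2)$ with the map $z_1^2+z_2^2$. In the model, the fiber over $-1$ retracts to the unit circle of $i\rr^2$, and so does $\cc^2\setminus\rr^2$. It follows that the inclusion of a fiber over $\Delta_c\cap\partial O$ into $\pi^{-1}(\Delta_c)\setminus D_0$ is a homotopy equivalence that takes $c$ to a meridian. Up to homotopy, $M\setminus D_0$ is therefore $P\times\partial O$ with two $2$-cells, the thimbles of $y_a$ and $y_b$, attached along $a$ and $b$. This gives the first assertion.

By (\ref{eq:U}), the exterior of $L_0$ in $U$ retracts to the union of the exterior of $D_0$ in $M$ and $\partial\nu L_0\cong S^*L$. These meet in a solid torus whose core is a meridian, so the second assertion follows from the Seifert--Van Kampen theorem.

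For the last one, we build $M$ from $N$ in three steps, all away from $\Lambda$. Enlarging the fiber from an annulus to $P$ adds $1$-handles. Enlarging the base by a band that encircles $O$ adds handles of index $1$ and $2$, since $P$ has only handles of index $0$ and $1$. The remaining two critical points add $2$-handles. As $N\cup D^*L^\circ$ is a tubular neighborhood of $L_0$, the exterior of $L_0$ is obtained from $\partial\nu L_0$ by handles of index $1$ and $2$. Turned upside down, it is obtained from $\partial U$ by handles of index $2$ and $3$.
\end{proof}

We use the lemma to extend $\rho_0$. The points $x_1,x_2$ divide $c$ into arcs $c_1,c_2$ and $a$ into arcs $a_1,a_2$, where $c_1,a_1$ run from $x_1$ to $x_2$ and $c_2,a_2$ run back. Define $\rho_P:\pi_1(P,x_1)\to G$ by collapsing $b$ to a point and reading off the labels
\[
c_1\mapsto m^{\pm1},\qquad c_2\mapsto 1,\qquad a_1\mapsto u,\qquad a_2\mapsto u^{-1},
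\]
with the sign of Lemma~\ref{lemma:U}. Then $\rho_P$ kills $a$ and $b$ and takes $c$ to $m^{\pm1}$. Sending the factor $\zz$ to the identity, we obtain from $\rho_P$ and $\rho_0$ a homomorphism $\pi_1(U\setminus L_0)\to G$. Denote by
\[
\rho:\pi_1(\partial U)\longrightarrow G
\]
its restriction to the boundary.

Because the crossings at $x_1$ and $x_2$ have opposite signs, $a'$ is freely homotopic to $(c_1c_2)^{\pm1}a_1(c_2c_1)^{\mp1}a_2$. Its image under $\rho_P$ is $[m,u]$ or $[m^{-1},u]$, and the second of these is conjugate to the inverse of the first. In either case
\begin{equation}\label{eq:aprime}
\ncl{\rho_P(a')^p}=\ncl{[m,u]^p}.
\end{equation}

The exterior of $L_0$ is an oriented bordism over $BG$ from $S^*L$ to $\partial U$, so $\rho_*[\partial U]=0$. Theorem~\ref{thm:cap} gives a cap $C$ of $\partial U$ with $\pi_1(C)=G$ that induces $\rho$. After rescaling $C$ and inserting a piece of the symplectization, we form the closed symplectic manifold
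\[
X=U\cup C.
\]
Let $K_p$ be the kernel of $\pi_1(\partial U)\to\pi_1(U\setminus L_p)$. This map is onto by Lemma~\ref{lemma:U}, since $L_p=\varphi^p(L_0)$, and for the same reason $K_p=\varphi^p_*(K_0)$. The Seifert--Van Kampen theorem gives
\[
\pi_1(X\setminus L_p)\cong G/\ncl{\rho(K_p)}.
\]
In view of (\ref{eq:aprime}), the next lemma completes the proof of Theorem~\ref{thm:fundamental}.

\begin{lemma}\label{lemma:kernel}
We have $\ncl{\rho(K_p)}=\ncl{\rho_P(a')^p}$.
\end{lemma}

\begin{proof}
A copy of $b$ in $P\times\partial O$ lies in $K_0$. By (\ref{eq:phi}), the corresponding copy of $\tau^p(b)$ lies in $K_p$. Since $b$ misses $c$ and meets $a$ once, it meets $a'$ once, and so $\tau^p(b)$ is freely homotopic to $b\,(a')^{\pm p}$. As $\rho_P(b)=1$, we get $\rho_P(a')^p\in\ncl{\rho(K_p)}$.

For the other inclusion, let $G_p=G/\ncl{\rho_P(a')^p}$, and let $f:\partial U\to BG_p$ and $f_P:P\to BG_p$ be maps inducing the reductions of $\rho$ and $\rho_P$. We know that $f_*$ kills $K_0$, and want to see that it kills $\varphi_*^p(K_0)$. It is enough to show that $f\circ\varphi^p$ is homotopic to $f$.

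Write $\partial U=Y_0\cup Y_1$, where
\[
Y_1=(\partial P\times B)\cup(P\times\partial O)
\]
and $Y_0$ is the closure of the rest. Let ${\rm pr}:Y_1\to P$ be the projection. It takes $Y_0\cap Y_1=\partial P\times\partial\Delta$ into $\partial P$. The space $Y_1$ deformation retracts to $P\times\partial O$, where $\rho$ is given by $\rho_P\circ{\rm pr}_*$, so we can assume that $f=f_P\circ{\rm pr}$ on $Y_1$. By (\ref{eq:phi}),
\[
f\circ\varphi^p=f\ \text{ on } Y_0,\qquad f\circ\varphi^p=f_P\circ\tau^p\circ{\rm pr}\ \text{ on } Y_1 .
\]
Now $\tau^p$ changes any path in $P$ with endpoints on $\partial P$ by inserting copies of $(a')^{\pm p}$, which $f_P$ sends to nullhomotopic loops. Since $BG_p$ is aspherical, $f_P\circ\tau^p$ is homotopic to $f_P$ relative to $\partial P$. Composing with ${\rm pr}$ gives a homotopy on $Y_1$ that extends over $Y_0$ as the constant homotopy.
\end{proof}

\section{Symplectic caps}\label{sec:caps}

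It remains to prove Theorem~\ref{thm:cap}. The implication from (1) to (2) is immediate, since the canonical spin$^c$ structure of a cap restricts to $\spc_\xi$. The spin$^c$ bordism groups of a point in degrees $0,1,2,3$ are $\zz,0,\zz,0$, so the Atiyah--Hirzebruch spectral sequence gives an exact sequence
\[
H_1(G;\zz)\longrightarrow\Omega_3^{{\rm spin}^c}(BG)\longrightarrow H_3(G;\zz).
\]
This accounts for the statement about perfect groups.

We prove that (2) implies (1) in two steps. The first treats the boundary of a Weinstein domain. As in \cite{AO2}, we extend a Lefschetz fibration over the disk to one over the sphere. Capping the boundary of the fiber with disks would impose unwanted relations, so we double the fiber instead. The facts we use about mapping class groups can be found in \cite{FM}.

\begin{proposition}\label{prop:weinstein}
Let $W$ be a connected $4$-dimensional Weinstein domain and let $\rho_W:\pi_1(W)\to G$ be a surjection onto a finitely presented group. Then $\partial W$ has a cap $C_0$ with $\pi_1(C_0)\cong G$, such that the inclusion of $\partial W$ induces the restriction of $\rho_W$.
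\end{proposition}

By \cite{LP} and \cite{AO1}, in the form given in \cite{GP}, $W$ is deformation equivalent to the total space of an exact Lefschetz fibration over a disk $\Delta_1$. Let $\Pi$ be its fiber and $v_1,\dots,v_n$ its vanishing cycles, which are non-zero in $H_1(\Pi)$. After stabilizing we have $b_1(\Pi)\geq2$. The double $\Sigma$ of $\Pi$ is then a closed surface of genus at least $2$, and it retracts onto $\Pi$ by folding.

We double once more. Choose a disk in $\Sigma\setminus\Pi$ and six points in its interior, and let $q:F\to\Sigma$ be the double cover that is branched at these points and trivial outside the disk. The preimage $A$ of the disk has genus $2$ and two boundary components. We regard $\Pi$ as a subsurface of one sheet of $F$. Then $\Pi$ is a retract of $F$, and the closure $Q$ of $F\setminus\Pi$ is connected. Fix a base point $*$ in the interior of $Q\setminus A$, and consider the surjection
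\[
\rho_F:\pi_1(F,*)\stackrel{q_*}{\longrightarrow}\pi_1(\Sigma)\longrightarrow\pi_1(\Pi)\longrightarrow\pi_1(W)\stackrel{\rho_W}{\longrightarrow}G .
\]

Call a simple closed curve in $F\setminus\{*\}$ {\it admissible}\/ if it is non-separating in $F$ and $\rho_F$ kills it. The curves $v_i$ are admissible. Let $\Gamma\subset\Mod(F,*)$ be the stabilizer of $\rho_F$. It contains the twists along admissible curves and the mapping classes supported in $A$. The point-pushing maps along elements of $\ker\rho_F$ form a normal subgroup of $\Gamma$, and we denote the quotient by $\overline\Gamma$.

Let $\mathcal M\subset\overline\Gamma$ be the monoid generated by the right-handed twists along admissible curves. It is invariant under conjugation, so $\mathcal M\cap\mathcal M^{-1}$ is a normal subgroup of $\overline\Gamma$. Call an admissible curve {\it good}\/ if its twist lies in this subgroup. By the braid relation,
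\begin{equation}\label{eq:once}
\text{an admissible curve that crosses a good curve exactly once is good.}
\end{equation}

\begin{lemma}\label{lemma:good}
The curves $v_1,\dots,v_n$ are good, and $\ker\rho_F$ is normally generated by finitely many good curves.
\end{lemma}

\begin{proof}
We first need one positive relation. The one we use comes from the familiar fibrations on blown-up ruled surfaces (compare \cite{K} and \cite{FS3}). Take a simple branched covering $\Sigma\to S^2$ of degree $6$, and let $Z$ be a regular fiber. The fibers form a family of six-point subsets of $\Sigma$. Its monodromy around each critical value is a right-handed half twist along an arc joining two points of $Z$, and the product of these half twists is trivial in $\Mod(\Sigma,Z)$. The union of $Z$ and the first arc lies in a disk. After applying a diffeomorphism of $\Sigma$, we may suppose that this disk and $Z$ are the ones used to define $q$, and that all the arcs miss $q(*)$.

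The preimage of each arc is a simple closed curve $z_i\subset F$ killed by $q_*$. It is non-separating, since an arc from one of the two endpoints to a third point of $Z$ lifts to a curve that crosses it once. So $z_i$ is admissible, and in the same way $z_1$ is non-separating in $A$. The half twists lift to the twists $t_{z_i}$, whose product is therefore isotopic to a deck transformation. The square of this product is trivial in $\Mod(F)$, so in $\Mod(F,*)$ it is the point-pushing map along some loop $\gamma$. Each $t_{z_i}$ preserves the surjection $q_*$, and hence $q_*(\gamma)$ is central in $\pi_1(\Sigma)$. This forces $q_*(\gamma)=1$, and so
\[
\Big(\prod t_{z_i}\Big)^2=1\quad\text{in }\overline\Gamma .
\]
Thus $z_1$ is good. Conjugating by mapping classes supported in $A$, we see that every curve that is non-separating in $A$ is good.

Choose disjoint one-holed tori $T_1,T_2\subset A$, and curves $\alpha_j,\beta_j\subset T_j$ that cross once. Given $v=v_i$, join $v$, $\alpha_1$ and $\alpha_2$ by a tripod that is otherwise disjoint from them and misses $\beta_1$, $\beta_2$ and $*$. This determines a four-holed sphere, three of whose boundary curves are $v$, $\alpha_1$, $\alpha_2$. The homomorphism $\rho_F$ is trivial on it, and each $\beta_j$ meets it in a single arc from $\alpha_j$ to the fourth boundary curve. In the lantern relation on this four-holed sphere, each of the six curves other than $v$ crosses $\beta_1$ or $\beta_2$ exactly once. These six curves are good by (\ref{eq:once}), and the relation shows that $v$ is good.

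Finally, we realize relators with the help of a spare handle, in the spirit of \cite{ABKP}. The map $\rho_F$ factors through $\pi_1(F/T_1)=\pi_1(F)/\ncl{\alpha_1,\beta_1}$. Since $G$ is finitely presented, the kernel of $\pi_1(F/T_1)\to G$ is normally generated by finitely many elements $w_k$. Cut $F$ along $\beta_1$ and collapse the two new boundary circles to points, so that $T_1$ becomes a disk containing both points. Every homotopy class of paths between two distinct points of a surface contains an embedded arc. Hence there is a simple closed curve $\gamma_k\subset F\setminus\{*\}$ that crosses $\beta_1$ once and represents $w_k$, up to conjugacy, in $\pi_1(F/T_1)$. It is good by (\ref{eq:once}). The curves $\alpha_1$, $\beta_1$ and $\gamma_k$ normally generate $\ker\rho_F$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weinstein}]
By Lemma~\ref{lemma:good}, there is a word $w$ in right-handed twists along admissible curves such that $t_{v_1}\cdots t_{v_n}w=1$ in $\overline\Gamma$. We may append to $w$ the twist along any good curve, followed by a positive word for its inverse. So we can assume that the curves occurring in $w$ normally generate $\ker\rho_F$.

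In $\Mod(F,*)$ the product $t_{v_1}\cdots t_{v_n}w$ is the point-pushing map along a loop $\gamma\in\ker\rho_F$. It therefore defines a Lefschetz fibration $h:X_1\cup X_2\to\Delta_1\cup\Delta_2=S^2$ with fiber $F$ and irreducible singular fibers, where
\[
X_1=W\cup(Q\times\Delta_1)
\]
and $X_2$ is the fibration over a disk given by $w$. We have $\pi_1(X_2)=\pi_1(F)/\ker\rho_F=G$. Define
\[
C_0=X_2\cup(Q\times\Delta_1).
\]
The two pieces meet in $Q\times\partial\Delta_1$, so $\pi_1(C_0)$ is the quotient of $G$ by the loop $\{*\}\times\partial\Delta_1$. This loop differs by $\gamma^{\pm1}$ from the boundary of the section of $X_2$ defined by $*$, and hence it is already nullhomotopic in $X_2$. Thus $\pi_1(C_0)=G$. The group $\pi_1(\partial W)$ is generated by a page $\Pi$ of its open book, and on this page the inclusion into $C_0$ induces $\rho_W$, as required.

We must still make $C_0$ symplectic and concave. The nullhomotopy just found closes $\{*\}\times\Delta_1$ to a $2$-cycle that is disjoint from $W$ and has intersection number $1$ with $F$. Its Poincar\'e dual $e$ satisfies $e(F)=1$ and $e|_W=0$. Let $\Theta_W$ be the $1$-form of the exact fibration on $W$. Extend $d\Theta_W$ by an area form of $Q$ to a closed, fiberwise positive $2$-form $\eta_1$ on $X_1$, and rescale so that $F$ has area $1$. Since $H_1(\Pi)\to H_1(F)$ is injective, $H_2(X_1;\rr)$ is spanned by $[F]$ and $H_2(W;\rr)$. Consequently $[\eta_1]=e|_{X_1}$.

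We now apply the Thurston--Gompf construction \cite[proof of Theorem~10.2.18]{GS}. Fix a closed form $\zeta$ representing $e$. Over the members of an open cover of $S^2$, that construction takes fiberwise positive forms $\zeta+d\kappa_j$, K\"ahler near the critical points, and patches them with a partition of unity $\{\chi_j\}$ on the base into $\eta=\zeta+d\sum(\chi_j\circ h)\kappa_j$. We use $\eta_1$, slightly extended, over a neighborhood of $\Delta_1$, and take $\chi_1=1$ on $\Delta_1$. If $\sigma$ is an area form on $S^2$, then $\eta+R\,h^*\sigma$ is symplectic for large $R$. On $W$ it equals $d(\Theta_W+R\,h^*\lambda_1)$, where $\lambda_1$ is a Liouville primitive of $\sigma$ on $\Delta_1$. This is the Liouville structure of the exact fibration, whose deformation class does not depend on the large constant $R$. After rounding corners, $W$ is thus a convex domain with the given contact boundary, and its complement $C_0$ is a cap.
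\end{proof}

The second step reduces Theorem~\ref{thm:cap} to Proposition~\ref{prop:weinstein}. Without the group $G$, a reduction of this kind was used by Conway and Etnyre \cite{CoE} and by Lazarev \cite{La} to construct caps in all dimensions.

Consider triples $\mathcal Y=(Y,\xi,\rho)$ as in Theorem~\ref{thm:cap}, up to contactomorphism and conjugation of $\rho$. A {\it move}\/ consists of attaching one Weinstein handle of index $1$ or $2$ to $Y\times[0,1]$, choosing an extension of $\rho$ to the resulting cobordism, and passing to the positive boundary. A $2$-handle is allowed only if $\rho$ kills its attaching circle. Write $\mathcal Y\prec\mathcal Y'$ if a finite sequence of moves leads from $\mathcal Y$ to $\mathcal Y'$, and let $\sim$ be the equivalence relation generated by $\prec$.

\begin{lemma}\label{lemma:upper}
If $\mathcal Y_1\sim\mathcal Y_2$, there is a triple $\mathcal Y'$ with $\mathcal Y_1\prec\mathcal Y'$ and $\mathcal Y_2\prec\mathcal Y'$.
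\end{lemma}

\begin{proof}
Suppose first that $\mathcal Y_1$ and $\mathcal Y_2$ are obtained from the same triple by one move each. The two attaching spheres are isotropic and of dimension at most $1$, so a small contact isotopy makes them disjoint. We can then attach both handles, and the two extensions of $\rho$ combine by the Seifert--Van Kampen theorem. The result is obtained from either $\mathcal Y_i$ by one move. In a general chain of moves and inverse moves from $\mathcal Y_1$ to $\mathcal Y_2$, this allows us to replace an inverse move followed by a move with a move followed by an inverse move. After finitely many replacements all the moves come first.
\end{proof}

\begin{lemma}\label{lemma:bordism}
If\/ $[Y,\spc_\xi,\rho]=0$, then $(Y,\xi,\rho)\sim(S^3,\xi_{\rm std},1)$.
\end{lemma}

\begin{proof}
We use three known results.
\begin{enumerate}
\item[(a)] Each homotopy class of cooriented plane fields on a closed oriented $3$-manifold contains an overtwisted contact structure, unique up to isotopy \cite{E1}.
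\item[(b)] Every closed connected contact $3$-manifold is obtained from $(S^3,\xi_{\rm std})$ by Legendrian surgeries and their inverses \cite{DG}.
\item[(c)] Suppose that an almost complex $4$-dimensional cobordism has handles of index at most $2$, and that its complex tangencies along the negative boundary form an overtwisted contact structure. Then the almost complex structure is homotopic, relative to that boundary, to one coming from a Weinstein structure with the same handles \cite[Theorem~13.1]{CE}.
\end{enumerate}

We claim that the equivalence class of $(Y,\xi,\rho)$ depends on $\xi$ only through $\spc_\xi$. If $\spc_\xi=\spc_{\xi'}$, the two plane fields are homotopic outside a ball. By (a), they become isotopic contact structures after taking connected sums with suitable overtwisted structures on $S^3$. By (b), each of these connected sums is effected by Legendrian surgeries and their inverses within the summand $S^3$. These are moves and inverse moves, with $\rho$ taken to be trivial on that summand throughout. This proves the claim. Since every spin$^c$ structure $\spc$ comes from a contact structure, each $(Y,\spc,\rho)$ now determines an equivalence class.

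Remove a ball from a connected nullbordism of $(Y,\spc_\xi,\rho)$. We obtain a spin$^c$ cobordism over $BG$ from $S^3$ to $Y$. Cut it into elementary cobordisms of index $1$, $2$ and $3$ with connected levels $(Y_i,\spc_i,\rho_i)$. It suffices to show that consecutive levels determine the same class.

If the index is $1$ or $2$, choose an overtwisted contact structure on $Y_i$ that induces $\spc_i$. It corresponds to a nowhere vanishing section of the positive spinor bundle over $Y_i$. This bundle has real rank $4$, so the section extends over the handle without zeros. The extension defines an almost complex structure inducing the given spin$^c$ structure. By (c), the elementary cobordism is a move, ending at a contact structure that induces $\spc_{i+1}$.

If the index is $3$, then $Y_i=Y_{i+1}\#(S^1\times S^2)$, and $\rho_i$ restricts to $\rho_{i+1}$ on the first summand. Moreover $\spc_i$ is the unique spin$^c$ structure that agrees with $\spc_{i+1}$ on that summand and whose first Chern class vanishes on $\{{\rm pt}\}\times S^2$. So a move of index $1$ leads from the level $Y_{i+1}$ to the level $Y_i$.
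\end{proof}

We can now finish the proof of Theorem~\ref{thm:cap}. Assume (2). By Lemmas~\ref{lemma:upper} and \ref{lemma:bordism}, some triple $(Y',\xi',\rho')$ can be reached by moves both from $(Y,\xi,\rho)$ and from the standard sphere. After further moves of index $1$, we may suppose that $\rho'$ is onto. Filling the sphere with the standard ball, we see that $(Y',\xi')$ bounds a Weinstein domain over which $\rho'$ extends. Proposition~\ref{prop:weinstein} then gives a cap $C_0$ of $(Y',\xi')$ with $\pi_1(C_0)=G$ that induces $\rho'$.

Let $V$ be the Weinstein cobordism from $Y$ to $Y'$ given by the moves, and let $\rho_V:\pi_1(V)\to G$ be the chosen extension of $\rho$ and $\rho'$. The union $C=V\cup_{Y'}C_0$ is a cap of $(Y,\xi)$. Seen from $Y'$, the handles of $V$ have index $2$ and $3$, so $\pi_1(Y')\to\pi_1(V)$ is onto. Its kernel is killed by $\rho'$, because $\rho'$ factors through $\rho_V$. The Seifert--Van Kampen theorem therefore gives $\pi_1(C)=G$, with the inclusion of $V$ inducing $\rho_V$. In particular the inclusion of $Y$ induces $\rho$, and Theorem~\ref{thm:cap} is proved.

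\begin{proof}[Proof of Corollary~\ref{cor:groups}]
The complement of a Weinstein neighborhood of a Lagrangian copy of $L$ is a cap of $(S^*L,\xi_L)$. Conversely, any such cap can be glued to $D^*L$. The fundamental group of the union is that of the cap modulo the normal closure of $\mu$. So the first statement follows from Theorem~\ref{thm:cap}.

For the second, a Lagrangian sphere has self-intersection $-2$. Conversely, let $G$ be the group of a smooth sphere of self-intersection $-2$ in a closed, simply connected $4$-manifold. It is finitely presented and normally generated by the meridian. It is perfect because the homology class of the sphere is primitive. The exterior has boundary $\rr P^3\cong S^*S^2$, so the fundamental class of this boundary vanishes in $H_3(G;\zz)$. By the last statement of Theorem~\ref{thm:cap}, the criterion just proved applies to $G$.
\end{proof}

\end{document}
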